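\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{externaltheorem}{Divisorial descent}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
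\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}

\title[Slopes and Campana rational curves]{Slope rationally connected orbifolds are Campana rationally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective $\QQ$-factorial klt pair with $\Delta=\sum(1-1/m_i)D_i$, and let $\alpha$ be a rational class in the interior of the nef cone of curves. We show that a multiple of $\alpha$ is the class of a very free Campana rational curve with contact orders exactly $m_i$ if and only if the orbifold tangent sheaf has positive minimal $\alpha$-slope. The divisor $-(K_X+\Delta)$ need not be nef or big.

For log smooth pairs we also prove Campana's conjectural characterizations of orbifold uniruledness and orbifold rational connectedness, for all integral multiplicities, finite or infinite.
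\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
The ground field is $\CC$. Throughout, $X$ is a normal projective variety of dimension $n\ge1$, and $D=\sum D_i$ is a reduced divisor with prime components $D_i$. The largest open set on which $(X,D)$ has simple normal crossings is denoted by $X^\circ$.

\subsection{Result}
Choose multiplicities $m_i\in\{2,3,\dots\}\cup\{\infty\}$ and set
\[
\Delta=\sum_i\Bigl(1-\frac1{m_i}\Bigr)D_i .
\]
Let $f:\PP^1\to X^\circ$ be nonconstant, with image not contained in $D$. We call $f$ a \emph{Campana rational curve} if $f^{-1}\lfloor\Delta\rfloor\subset\{\infty\}$ and, for each finite $m_i$, all nonzero coefficients of $f^*D_i$ are at least $m_i$. The pair is \emph{Campana uniruled}, respectively \emph{Campana rationally connected}, if some family of such curves with fixed contact orders has dominant one-point, respectively two-point, evaluation.

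Let $\pi:\cX\to X^\circ$ be the stack of $m_i$-th roots along the $D_i$ with $m_i<\infty$. We call it the \emph{root stack of the pair}. Put
\[
\cB=\pi^*\lfloor\Delta\rfloor,\qquad \cT=T_{\cX}(-\log\cB).
\]
For a map $g$ from a complete curve to $\cX$, let $[g]\in N_1(X)$ be the class of $\pi\circ g$. A map $g:\PP^1\to\cX$ is \emph{free} if $g^*\cT$ is globally generated, and \emph{very free} if $g^*\cT$ is ample. Let $\Nef_1(X)$ be the dual of the pseudoeffective cone. If $X$ is $\QQ$-factorial and $\alpha\in\Nef_1(X)$, the \emph{minimal slope} is
\[
\mu_\alpha=\inf_{\cQ}\frac{c_1(\cQ)\cdot\alpha}{\rk\cQ},
\]
where $\cQ$ runs over the nonzero torsion-free quotients of $\cT$. It is finite, since an ample twist of $\cT$ is generically generated by sections. As a function of $\alpha$ it is homogeneous and concave, hence continuous on the interior of $\Nef_1(X)$. Following Campana \cite{Cam}, the pair is \emph{slope rationally connected} if $\mu_\alpha>0$ for some $\alpha$.

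\begin{theorem}\label{thm:main}
Suppose that $(X,\Delta)$ is $\QQ$-factorial and klt. Let $\alpha$ be a rational class in the interior of $\Nef_1(X)$. Then $\mu_\alpha>0$ if and only if there is a very free map $g:\PP^1\to\cX$ such that, for $f=\pi\circ g$,
\begin{itemize}
\item $f_*[\PP^1]$ is a positive multiple of $\alpha$;
\item $f$ misses $D_i\cap D_j$ whenever $i\ne j$;
\item every contact of $f$ with $D_i$ has order exactly $m_i$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
If $(X,\Delta)$ is klt, the following are equivalent.
\begin{enumerate}
\item $(X,\Delta)$ is Campana rationally connected.
\item $\cT$ has ample pullback to some smooth projective curve $C\to\cX$, of any genus.
\item A small $\QQ$-factorialization of $(X,\Delta)$ is slope rationally connected.
\item There is a very free map $\PP^1\to\cX$ whose class is interior to $\Nef_1(X)$ and whose contacts are as in Theorem~\ref{thm:main}.
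\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:campana}
Suppose that $(X,D)$ is log smooth. Infinite multiplicities are allowed.
\begin{enumerate}
\item $(X,\Delta)$ is Campana uniruled if and only if $K_X+\Delta$ is not pseudoeffective.
\item $(X,\Delta)$ is Campana rationally connected if and only if it is slope rationally connected.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:campana} proves both parts of \cite[Conjecture~11.5]{Cam} for integral multiplicities. Integrality cannot be dropped, see Section~\ref{sec:examples}. When all $m_i$ are infinite, part (2) characterizes the $\A^1$-connected smooth quasi-projective varieties.

The closest earlier work is that of Chen and Tseng \cite[Theorems~0.1 and~6.1]{CT2}. They prove assertion (4) of Corollary~\ref{cor:main} when $-(K_X+\Delta)$ is nef and big. Z.~Xu \cite{Xu} independently treats klt Fano varieties. Curves of higher genus had been constructed in these cases in \cite{JLR1,LT}. Theorem~\ref{thm:main} replaces the weak Fano hypothesis by a necessary and sufficient one, and it determines all the interior rays that occur. On Fano varieties one can reach these rays from the fibers of Mori fiber spaces, as explained in \cite[\S5]{JLR2}. In general, to our knowledge, Theorem~\ref{thm:main} is new even for smooth $X$ and $\Delta=0$. In Theorem~\ref{thm:campana} the main point is (2). If the multiplicities are all finite or all infinite, (1) can also be deduced from \cite{BDPP} together with \cite[Proposition~3.2]{CT2} or \cite{CT1}.

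We do not treat classes on the boundary of $\Nef_1(X)$. In particular, let $U$ be a smooth quasi-projective variety containing a complete curve on which $T_U$ is ample. Our results show that $U$ is $\A^1$-connected, and that it contains a very free $\PP^1$ if it is the smooth locus of a projective klt variety. We do not know whether the latter holds for every $U$.

Part~\ref{part:exist} proves Theorem~\ref{thm:campana}. Part~\ref{part:class} proves Theorem~\ref{thm:main} for log smooth pairs. Part~\ref{part:klt} passes to klt pairs by the descent method of \cite{CT2}.

\part{Smooth case: existence}\label{part:exist}

\section{Overview: existence}
In this part $(X,D)$ is log smooth, except in Lemma~\ref{lem:converse}. We prove the following.

\begin{theorem}\label{thm:exist}
Consider maps $h:\PP^1\to\cX$ with nonconstant coarse map and $h^{-1}(\cB)\subset\{\infty\}$.
\begin{enumerate}
\item If $K_X+\Delta$ is not pseudoeffective, some family of such maps dominates $\cX$.
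\item If $\mu_\alpha>0$ for some $\alpha\in\Nef_1(X)$, some such map is very free.
\end{enumerate}
\end{theorem}

\subsection{Proof strategy}
The polynomial realization theorem of Guo and Xie \cite{GX} produces a rational curve through the generic point of a curve $C$ of positive anticanonical degree. We use it in a form relative to $C$. In that form the restricted tangent bundle may be replaced by any subsheaf $\cN$ of full rank and positive degree, and the rational curve is tangent to a positive line subbundle of $\cN$. If $\mu_\alpha>0$, we can take for $\cN$ the sum of a positive line bundle, pointing in a direction of our choice, and line bundles of degree zero. The rational curve must then leave in the chosen direction. Varying the direction gives a dominant family through one point.

\section{An affine line with a prescribed direction}
The next lemma is a relative version of \cite[Theorem~4.2 in v1]{GX} and \cite[Lemma~2.1]{CT2}. The method is theirs. We give the proof because the genus of $C$ must not enter the hypothesis.

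\begin{lemma}\label{lem:poly}
Let $C$ be a smooth projective curve, $W\to C$ a smooth quasi-affine morphism, and $s$ a section. Suppose that $\cN=s^*T_{W/C}$ has degree $d>0$. Then there are a finite cover $\rho:C'\to C$, a line bundle $M$ of positive degree on $C'$, an open set $\Omega\subset\Tot(M)$ containing the zero section and the generic fiber, and a $C$-morphism $\Phi:\Omega\to W$ which equals $s\circ\rho$ on the zero section and is nonconstant on the generic fiber.
\end{lemma}

\begin{proof}
Write $W$ as an open subset of a closed subscheme $\overline W\subset\Tot(A^{\oplus b})$, where $A$ is a line bundle of degree $a>0$ on $C$. Let the generic fiber of $\overline W$ be defined by equations of degree at most $\delta$, with $\delta\ge1$. Put $q=\rk\cN$ and $H_k=\sum_{j\le k}1/j$. Choose $k$ so large that $\tau=dH_k/(2qk)$ satisfies $k\tau>a\delta$.

Let $J\to C$ be the scheme of $k$-jets of arcs in the fibers of $W$ that are based at $s$. Locally on $C$ it is an affine space, on which rescaling the arc parameter $t$ acts with weights $1,\dots,k$, each repeated $q$ times. Thus $P=[(J\setminus0)/\Gm]$ is a bundle of weighted projective stacks, of total dimension $qk$. Let $\xi=c_1(\OO_P(1))$, and let $F$ be the class of a fiber.

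Let $P_j\subset P$ be the locus of jets that are constant modulo $t^j$. On $P_j$, the $j$-th coefficient is a section of $\cN\otimes\OO(j)$ which cuts out $P_{j+1}$ transversely. Since $P_1=P$ and $P_{k+1}=\emptyset$,
\[
0=\prod_{j=1}^k c_q(\cN\otimes\OO(j))=(k!)^q\bigl(\xi^{qk}+dH_k\,\xi^{qk-1}F\bigr).
\]
Hence $(\xi+\tau F)^{qk}=(qk\tau-dH_k)\,\xi^{qk-1}F<0$. By Kleiman's theorem, $\xi+\tau F$ is negative on some curve $C'\to P$. This curve is finite over $C$, because $\xi$ is relatively ample. The line bundle $M=\OO(-1)|_{C'}$ has degree greater than $\tau\deg\rho$. The $k$-th infinitesimal neighborhood of its zero section maps to $W$, nonconstantly on the fibers.

The coordinates of this map have coefficients $\gamma_j\in H^0(C',\rho^*A\otimes M^{-j})^{\oplus b}$ for $0\le j\le k$. These vanish when $j\tau\ge a$. So $\Phi=\sum\gamma_jt^j$ is a morphism $\Tot(M)\to\Tot(A^{\oplus b})$ of degree less than $k/\delta$ in $t$. Each equation of $\overline W$ pulls back to a polynomial of degree less than $k$ which vanishes modulo $t^{k+1}$. Therefore $\Phi$ maps into $\overline W$.

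The closed set $\Phi^{-1}(\overline W\setminus W)$ misses the zero section. A curve in it dominating $C'$ would give, on a finite cover of $C'$, a rational section of $M$ without zeros. This is impossible since $\deg M>0$. So we can take $\Omega=\Phi^{-1}(W)$.
\end{proof}

\begin{proposition}\label{prop:direction}
Let $g:C\to\cX$ be a smooth projective curve meeting $X\setminus D$. Put $K=\overline{\CC(C)}$, and let $x\in\cX(K)$ be the generic point of $g$. Let $\cN\subset g^*\cT$ be a subsheaf of rank $n$ and positive degree. Then there is a nonconstant map $h:\A^1_K\to(\cX\setminus\cB)_K$ with $h(0)=x$ whose leading Taylor coefficient at $0$ spans, on a finite cover of $C$, a line subbundle of positive degree in the pullback of $\cN$.
\end{proposition}

\begin{proof}
\emph{Frames.} We adapt the construction of \cite[Proposition~3.2]{CT2}. Let $\cD_i\subset\cX$ be the reduced preimage of $D_i$, and let $A$ be very ample on $X$. For a $C$-scheme $T$, a $T$-point of $W$ consists of a map $u:T\to\cX$ and isomorphisms $u^*\mathcal L\simeq(g^*\mathcal L)_T$ for $\mathcal L=\pi^*A$ and for each $\mathcal L=\OO(\cD_i)$. When $m_i=\infty$, we require the isomorphism to match the canonical sections. The map $g$ gives a section $s$ of $W\to C$.

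The map to $X$ and the frame of $A$ are parametrized by a bundle of punctured affine cones over $C$. The data indexed by $i$ are affine over $X\times C$. This is clear if $m_i=\infty$. If $m_i<\infty$, the root and its frame amount to a section $v$ of $g^*\OO(\cD_i)$ together with an isomorphism $g^*\OO(m_i\cD_i)\simeq\OO(D_i)$ taking $v^{m_i}$ to the canonical section. Hence $W$ is a scheme, quasi-affine over $C$.

The components of $\cB$ define a smooth morphism from $\cX$ to a product $\mathcal A$ of copies of $[\A^1/\Gm]$, with relative tangent bundle $\cT$. The scheme $W$ is a torus torsor over $\cX\times_{\mathcal A}C$. So $W\to C$ is smooth, and $s^*T_{W/C}$ is an extension of $g^*\cT$ by a trivial bundle. Let $\widetilde\cN\subset s^*T_{W/C}$ be the preimage of $\cN$.

\smallskip\noindent\emph{Shrinking the normal bundle.} Consider a subsheaf of $s^*T_{W/C}$ of colength one at $c\in C$, and let $z$ be a uniformizer at $c$. Near $s(c)$ there are relative \'etale coordinates $x_1,x_2,\dots$, vanishing on $s$, in which the subsheaf is spanned by $z\partial_1,\partial_2,\dots$. Delete the part of the fiber $W_c$ outside this chart, and adjoin $x_1/z$. The new scheme is smooth and quasi-affine over $C$ and has the same generic fiber. The section lifts, and its normal bundle is the given subsheaf. After finitely many such steps we have $s^*T_{W/C}=\widetilde\cN$.

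\smallskip\noindent\emph{The leading coefficient.} Apply Lemma~\ref{lem:poly}, and let $h$ be the projection to $\cX$ of the generic fiber of $\Phi$. It misses $\cB$ because $x$ does. The first nonconstant term of $\Phi$ along the zero section is a nonzero map $M^j\to\rho^*\widetilde\cN$ with $j\ge1$. As $\deg M>0$, it does not factor through the trivial subbundle. Its projection $M^j\to\rho^*\cN$ is therefore nonzero, and is the leading coefficient of $h$.
\end{proof}

\section{From slopes to Campana rational connectedness}
We use three facts about a smooth projective variety $P$. The cone $\Nef_1(P)$ is the closed cone generated by curves in covering families \cite{BDPP}. The rays of irreducible such curves are dense in it \cite{LX}. Maximal slopes with respect to a class in $\Nef_1(P)$ are additive under tensor products of vector bundles \cite[Theorem~4.2]{GKP}.

\begin{lemma}\label{lem:curves}
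Suppose that $\mu_\alpha>0$. Then there are a smooth projective curve $g:C\to\cX$ meeting $X\setminus D$ and an injection $L^{\oplus n}\to g^*\cT$ with $L$ a line bundle of positive degree. In particular $g^*\cT$ is ample. The ray of $[g]$ can be taken arbitrarily close to that of $\alpha$.
\end{lemma}

\begin{proof}
Take a Galois Kawamata cover $\kappa:X'\to X$, with $X'$ smooth, which factors through a flat map $X'\to\cX$. Let $V$ be the pullback of $\cT$, and put $\alpha'=\kappa^*\alpha$. The last Harder--Narasimhan quotient of $V$ is Galois invariant, so it descends at the generic point. By flatness it is the pullback of a torsion-free quotient of $\cT$. The minimal $\alpha'$-slope of $V$ is thus $\lambda=(\deg\kappa)\mu_\alpha>0$. This also shows that our slope condition agrees with that of \cite{Cam}. If $n=1$, take $C=X'$.

Otherwise let $P\to X'$ be the bundle of lines in $V^{\oplus n}$, and put $\xi=c_1(\OO_P(1))$. Define $\theta\in N_1(P)$ by
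\[
(a\xi+E)\cdot\theta=E\cdot\alpha'-a\lambda,\qquad E\in N^1(X').
\]
If an integral divisor $a\xi+E$ is effective, then $a\ge0$ and $\OO(-E)$ embeds in $\operatorname{Sym}^a((V^\vee)^{\oplus n})$. This gives $-E\cdot\alpha'\le-a\lambda$. So $\theta\in\Nef_1(P)$, and $\xi\cdot\theta<0$. Let $C$ be the normalization of a general member of a covering family of irreducible curves whose ray is close to that of $\theta$. Then $L=\OO_P(-1)|_C$ has positive degree. The tautological map $\OO_P(-1)^{\oplus n}\to V$ is generically an isomorphism on $P$, hence on $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
A map $h$ from Proposition~\ref{prop:direction} extends to $\PP^1_K\to\cX_K$ after composition with $t\mapsto t^m$, where $m$ is the product of the finite $m_i$. This does not change its leading coefficient. The maps in the theorem fall into countably many irreducible families, in each of which the contact orders with $\cB$ at $\infty$ are constant.

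(1) Choose a curve of negative $(K_X+\Delta)$-degree which lies neither in $D$ nor in the closed locus swept out by any nondominant family. A finite cover of it lifts to $g:C\to\cX$. Apply Proposition~\ref{prop:direction} with $\cN=g^*\cT$, and specialize at a very general point of $C$. The resulting map belongs to a dominant family.

(2) Take $g$ and $L\otimes\CC^n\subset g^*\cT$ from Lemma~\ref{lem:curves}, and a subsheaf $L_0\subset L$ of degree zero. A rational section of $L$ identifies $T_x\cX$ with $K^n$. For a line $\ell\subset\CC^n$, put
\[
\cN_\ell=L\otimes\ell+L_0\otimes\CC^n\simeq L\oplus L_0^{\oplus(n-1)}.
\]
This subsheaf has positive degree. On any finite cover, its only line subbundle of positive degree is $L\otimes\ell$. So for each $\ell$, Proposition~\ref{prop:direction} gives a map $h$ over $K$ with $h(0)=x$ and leading direction $\ell$.

The maps over $K$ with $h(0)=x$ also form countably many irreducible families. If one of them sweeps out a proper subvariety of $X_K$, its leading directions lie in the tangent cone of that subvariety at $x$. This cone meets $\CC^n\subset K^n$ in a proper Zariski closed subset. Countably many such subsets do not cover $\CC^n$, so some family is dominant. Tangent vectors to the family give sections of $h^*\cT$ vanishing at $0$. By generic smoothness they span the generic fiber when $h$ is general, so $h^*\cT$ is ample. Finally, specialize from $K$ to $\CC$.
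\end{proof}

The converse implications are standard. In the next lemma $X$ may be singular.

\begin{lemma}\label{lem:converse}
\begin{enumerate}
\item Let $f$ be a general member of a family which makes $(X,\Delta)$ Campana uniruled, respectively Campana rationally connected. Then a finite cover of $f$ lifts to $g:C\to\cX$ with $g^*\cT$ of positive degree, respectively ample.
\item If $X$ is $\QQ$-factorial and $g^*\cT$ is ample for a general member $g$ of a covering family, then $\mu_{[g]}>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S=f^{-1}(D)$, with its reduced structure. Deformations with fixed contact orders give sections of $f^*T_X(-\log D)/T_{\PP^1}(-S)$ which span its generic fiber. In the rationally connected case, those vanishing at a general point already span it.

Choose $\rho:C\to\PP^1$ such that $f\circ\rho$ lifts to $g$. At a contact of order $c\ge m_i$, the root coordinate is a unit times $z^{c/m_i}$, and its $z$-derivative is regular on $C$. So $df$ maps $\rho^*(T_{\PP^1}(-\infty))$ into $g^*\cT$, and the saturation of the image has positive degree. Since $\pi^*T_X(-\log D)\subset\cT$, the sections above show that the quotient bundle is nef, respectively ample.

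(2) For a quotient $\cQ$ of rank $q$, the map $\bigwedge^q\cT\to\det\cQ$ is nonzero on a general member. So $c_1(\cQ)\cdot[g]$ is a positive integer.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:campana}}
The general maps of Theorem~\ref{thm:exist} project to Campana rational curves. If $h$ is very free, its deformations with fixed contacts along $\cB$ have smooth two-point evaluation, because $H^1(h^*\cT(-2))=0$. All contact orders are constant on a dense open subset of such a family. The converses follow from Lemma~\ref{lem:converse}, since $c_1(\cT)=-\pi^*(K_X+\Delta)$. \qed

\begin{remark}
Campana also admits orbifold morphisms from an orbifold $\PP^1$ of negative canonical degree. Lemma~\ref{lem:converse} holds for these, with the orbifold tangent bundle of the source in place of $T_{\PP^1}(-\infty)$. So Theorem~\ref{thm:campana} holds with either definition.
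\end{remark}

\part{Smooth case: curve classes}\label{part:class}

\section{Overview: curve classes}
From now on all $m_i$ are finite, so $\cT=T_\cX$. The goal of this part is the following.

\begin{theorem}\label{thm:class}
Suppose that $(X,D)$ is log smooth. Let $\alpha$ be a rational class in the interior of $\Nef_1(X)$ with $\mu_\alpha>0$. Then a positive multiple of $\alpha$ is the class of a very free map $\PP^1\to\cX$.
\end{theorem}

We shall pass to finite \'etale covers. So in Proposition~\ref{prop:key} and Sections~\ref{sec:prep}--\ref{sec:attach}, $\cX$ is any connected smooth proper Deligne--Mumford stack with trivial generic stabilizer and projective coarse space $X$. An \emph{orbifold line} is a root stack $\varpi:\cP\to\PP^1$ along finitely many points, possibly none. For $f:\cP\to\cX$, let $e(f)$ be the least degree of a summand of $\varpi_*f^*T_\cX$. For a divisor $\Xi$ on $\PP^1$, we then have
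\[
H^1(\cP,f^*T_\cX(-\varpi^*\Xi))=0\quad\Longleftrightarrow\quad\deg\Xi\le e(f)+1 .
\]

\begin{proposition}\label{prop:key}
Let $N\in N^1(X)_{\mathbb R}$. Suppose that
\begin{equation}\label{eq:cheap}
\inf\Bigl\{\frac{N\cdot[f]}{e(f)}\ :\ f:\PP^1\to\cX\text{ is very free}\Bigr\}=0 .
\end{equation}
Then $N\cdot[g]\ge0$ for every smooth projective curve $g:C\to\cX$ with $g^*T_\cX$ ample.
\end{proposition}

\subsection{Proof strategy}
If Theorem~\ref{thm:class} failed, the cone of very free rational curves would have a supporting hyperplane $N$ passing through an interior class of positive slope. A Grauert--M\"ulich argument shows that such an $N$ satisfies \eqref{eq:cheap}, and Proposition~\ref{prop:key} then gives a contradiction.

To prove the proposition, we degenerate a multiple of $[g]$ to a union of rational curves $Z_j$. Compare Tian and Zong \cite{TZ}, who show that rational curves generate all curve classes. The $Z_j$ need not be free, so a rational curve needs special points, which we call anchors, at which they can be attached. Attaching $Z_j$ and smoothing uses up an anchor, but it creates contacts with the neighbors of $Z_j$. A Frobenius pullback turns these contacts into new anchors. Because the full fiber has intersection number zero with each of its components, attaching all the $Z_j$ restores the supply of anchors. The procedure can thus be repeated indefinitely. It uses up some of the positivity $e(f)$, but by \eqref{eq:cheap} this can be replaced at negligible cost in $N$-degree. If $N\cdot[g]$ were negative, we would eventually reach a very free rational curve of negative $N$-degree.

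\section{Preparation on orbifold lines}\label{sec:prep}
We use the usual deformation theory of maps from tame twisted curves \cite{AV,HR}. Given a family of such curves, a relative effective divisor $\Xi$, and a map $\Xi\to\cX$, the stack of maps extending it is smooth over the base at each $f$ with $H^1(f^*T_\cX(-\Xi))=0$. This also holds over a finitely generated ring. The \emph{jet of length $k$} of $f:\cP\to\cX$ at $x\in\PP^1$ is its restriction to $\varpi^*(kx)$.

\begin{lemma}\label{lem:glue}
Let $f_1,f_2:\PP^1\to\cX$ be maps, and let $\Xi_i$ be effective divisors with $\deg\Xi_i\le e(f_i)$. Then there is $f:\PP^1\to\cX$ of class $[f_1]+[f_2]$, with $e(f)\ge e(f_1)+e(f_2)$, which restricts to $f_i|_{\Xi_i}$ on disjoint copies of the $\Xi_i$.
\end{lemma}

\begin{proof}
The deformations of $f_i$ that fix $f_i|_{\Xi_i}$ pass through a general point. So we may assume that the two maps meet away from the $\Xi_i$. On their nodal union, the pullback of $T_\cX$ has no $H^1$ after twisting down by degree at most $e(f_1)+1$ on the first component and at most $e(f_2)$ on the second. Smooth the node and use semicontinuity.
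\end{proof}

The next lemma combines Koll\'ar's combs with conjugate teeth \cite{Kol1} and the Grauert--M\"ulich argument, for which see also \cite{LR}.

\begin{lemma}\label{lem:GM}
Let $\beta\ne0$ be the class of a free map $\PP^1\to\cX$. There is a component $M$ of the space of free maps, of class a positive integral multiple of $\beta$, such that $\ev:M\times\PP^1\to\cX$ has geometrically irreducible generic fiber. A general $f\in M$ satisfies $e(f)\ge\mu_{[f]}-n$.
\end{lemma}

\begin{proof}
Put $K=\CC(X)$. Over some finite extension $K'\ne K$ there is a free map of class $\beta$ sending $0$ to the generic point. Embed $\Spec K'$ in $\A^1_K$, attach this map there to a contracted $\PP^1_K$, and mark $\infty$. This is an unobstructed $K$-point of the stack of pointed stable maps through the generic point. The component containing it is geometrically irreducible, and its general member is free with smooth domain. This gives $M$.

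Shrink $M$ so that the splitting type of $f^*T_\cX$ is constant. Let $Q$ be the quotient of $\ev^*T_\cX$ formed by the lowest summands, up to the first gap of size at least $2$ between consecutive degrees. Let $S$ be the kernel, which is zero if there is no gap. On $\{f\}\times\PP^1$, the relative tangent bundle $T_{\ev}$ is the kernel of
\[
\bigl(H^0(f^*T_\cX)\otimes\OO\bigr)\oplus\OO(2)\longrightarrow f^*T_\cX ,
\]
so its summands have degree at least $-1$. Those of $\mathcal Hom(S,Q)$ have degree at most $-2$. Hence the derivative $T_{\ev}\to\mathcal Hom(S,Q)$ of $S$ along the fibers vanishes, and $S$ descends to the generic point of $\cX$. As $\ev$ is flat, $Q$ is the pullback of a torsion-free quotient of $T_\cX$. Its slope on $f$ is at most $e(f)+n$.
\end{proof}

The lifting of Frobenius pullbacks to characteristic zero is used in \cite{JLR1} to construct free curves. Here it produces ramification at many points without raising the genus.

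\begin{lemma}\label{lem:frob}
Let $\cP$ be an orbifold line with roots of order $r$ at $x_1,\dots,x_b\in\A^1$, with root coordinates $\zeta_\nu$. Let $f:\cP\to\cX$ satisfy $e(f)\ge kb$, where $k\ge1$. Let $d_1,\dots,d_b$ be positive multiples of $r$. For each large prime $p\equiv1\pmod{\prod d_\nu}$ there is an orbifold line $f':\cP'\to\cX$ such that:
\begin{enumerate}
\item $[f']=p[f]$ and $e(f')\ge p\,e(f)$;
\item $\cP'$ has $b$ roots of order $r$, and $f'$ agrees with $f$ on their residual gerbes;
\item for each $\nu$ there are $(p-1)/d_\nu$ ordinary points at which, in a local coordinate $z$, the jet of length $kd_\nu$ of $f'$ is obtained from $f$ by substituting $\zeta_\nu=z^{d_\nu/r}$. All these points are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Spread out the data, and line bundles spanning $N^1(X)$, over a finitely generated ring $R\subset\CC$. Over $R$, take parameters $x'_1,\dots,x'_b,\epsilon$, and let $\cP'$ have roots of order $r$ at the $x'_\nu$. In the affine coordinate $y$ centered at $x'_\nu$, put
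\[
\phi_\nu(y)=y\,\bigl(y^{(p-1)/d_\nu}-\epsilon\bigr)^{d_\nu},\qquad \Xi_\nu=\{\phi_\nu^k=0\}.
\]
Each $\Xi_\nu$ is flat of degree $kp$. We work on the open set of parameters where they are disjoint. Since $r\mid d_\nu$, the map $x_\nu+\phi_\nu$ lifts to the root stacks near $\Xi_\nu$. On $\Xi_\nu$ we prescribe its composite with $f$.

Take a closed point of $\Spec R$ of characteristic $p$, and set $x'_\nu=x_\nu^{1/p}$ and $\epsilon=0$. Then $\phi_\nu=y^p$. So the composite of $f$ with the $p$-th power map $\mathrm{Fr}:\cP'\to\cP$ has the prescribed values. The bundle $\varpi'_*\mathrm{Fr}^*f^*T_\cX$ contains the Frobenius pullback of $\varpi_*f^*T_\cX$ as a subsheaf of full rank. Hence
\[
e(f\circ\mathrm{Fr})\ge p\,e(f)\ge\textstyle\sum_\nu\deg\Xi_\nu .
\]
The stack of solutions is therefore smooth over the parameter space at this point. So it has a $\CC$-point over $R\subset\CC$ with $\epsilon\ne0$ and $e\ge p\,e(f)$. The simple zero of $\phi_\nu$ gives (2), and its other zeros give (3).
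\end{proof}

\section{Prescribing a jet at one stacky point}\label{sec:jet}
Let $\cP_r$ be the orbifold line with a single root, of order $r$, at $0$. We shall use the next proposition both to create anchors and to remove stacky points. For quasi-projective varieties and $r=1$, jet interpolation is due to J.~Xu and Z.~Xu \cite{XX}. Related analytic approximation theorems are proved in \cite{DGX}. The substitution $\Gamma(z)(z^\nu)$ used below comes from the theory of analytic discs \cite{Pol}, and the last step of the proof is in the spirit of \cite{Kol2}.

\begin{proposition}\label{prop:jet}
Suppose that $\cX$ has a very free rational curve. After replacing $\cX$ by a connected finite \'etale cover, the following holds for all $r,k\ge1$. Every map $\varpi^*(k\cdot0)\to\cX$ extends to a map $c:\cP_r\to\cX$ with $e(c)\ge k$.
\end{proposition}

\begin{proof}
Let $X^*\subset\cX$ be the locus of trivial stabilizers. Fix $x\in X^*$ on a very free curve. Let $M$ be a component of the space of very free maps with $\infty\mapsto x$.

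\smallskip\noindent\emph{Joining two discs.} Let $\delta$ be a holomorphic map from a neighborhood of $\{|z|\le1\}\subset\cP_r$ to a linear quotient chart of $\cX$. Suppose that the loop $\delta|_{|z|=1}$ lies in $X^*$ and lifts to a loop in $M$ under $\ev_0$. We show that the jet of $\delta$ at $0$ extends as required.

Write $z=\zeta^r$, and diagonalize the action of $\mu_r$ on the chart, with weights $0\le w_i<r$. Fix $y$ close to $x$, and use coordinates at $x$. For small $u,v\in\CC^n$, put
\[
\delta_0(z,u)=\delta+z^k(\zeta^{w_i}u_i)_i,\qquad \delta_\infty(z,v)=y+v/z .
\]
For $z$ near the unit circle these are local coordinate systems on $X^*$. On the space of all very free maps, $(\ev_0,\ev_\infty)$ is a submersion. So $(\delta_0,\delta_\infty)$ lifts continuously to that space for $|z|=1$ and small real $u,v$. Approximate by a real analytic lift and complexify. We obtain a holomorphic family of maps $\Gamma(z,u,v):\PP^1\to\cX$ with values $\delta_0(z,u)$ at $0$ and $\delta_\infty(z,v)$ at $\infty$. It is defined for small complex $u,v$, and for $z$ near the closure of an annulus $A=\{\rho^{-2}<|z|<\rho^2\}$ with $\rho>1$.

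Put $A_0=\{\rho^{-2}<|z|<\rho^{-1}\}$ and $A_\infty=\{\rho<|z|<\rho^2\}$. For large $\nu$ we can write
\[
\Gamma(z,u,v)(z^\nu)=
\begin{cases}
\delta_0\bigl(z,u+P_\nu(z,u,v)\bigr),& z\in A_0,\\
\delta_\infty\bigl(z,v+Q_\nu(z,u,v)\bigr),& z\in A_\infty .
\end{cases}
\]
Here $P_\nu$, $Q_\nu$ and their derivatives in $(u,v)$ tend to zero uniformly as $\nu\to\infty$. Let $\Pi_-$ take the negative part of a Laurent series on $A_0$, and let $\Pi_+$ take the positive part of one on $A_\infty$. Both are bounded operators, for the supremum norms, with values in the bounded holomorphic functions on $A$. By the contraction principle, for large $\nu$ there are small holomorphic functions $u,v$ on $A$ with
\[
u=-\Pi_-P_\nu(z,u,v),\qquad v=-\Pi_+Q_\nu(z,u,v).
\]
Then $u+P_\nu$ extends to a small function on $|z|<\rho^{-1}$, and $v+Q_\nu$ extends to a small function on $\rho<|z|\le\infty$. The three maps $\delta_0(z,u+P_\nu)$, $\Gamma(z,u,v)(z^\nu)$ and $\delta_\infty(z,v+Q_\nu)$ glue to a map $c:\cP_r\to\cX$, which is algebraic by GAGA. It has the given jet, and $c(\infty)=y$.

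The points $y$ fill a ball. So one of the countably many families of maps with this jet has dominant evaluation at $\infty$. For its general member, $(\varpi_*c^*T_\cX)(-k)$ is generically generated by sections. That is, $e(c)\ge k$.

\smallskip\noindent\emph{Lifting the loop.} Over a dense Zariski open set $O\subset X^*$, the map $\ev_0$ on $M$ is a topological fiber bundle. Let $d(M)$ be the number of components of its fiber. Any jet is the jet of a germ $\delta$ meeting $O$. After rescaling $z$, the unit circle maps into $O$. If $d(M)=1$, this loop lifts and we are done. In general some power of it lifts. Applying the first step to $\delta(z^b)$, with $r=1$, $\delta$ transverse to a prime divisor $B\subset\cX$ and $k>b$, we find a very free curve of positive degree on $B$.

\smallskip\noindent\emph{The \'etale cover.} Let $\cX_M$ be the normalization of $\cX$ in the algebraic closure of $\CC(X)$ in $\CC(M\times\PP^1)$. It has degree $d(M)$ over $\cX$, and the family $M$ lifts to it with connected general fiber. Choose $M$ with $d(M)$ minimal. It remains to show that $\cX_M\to\cX$ is \'etale. By purity, it is enough to rule out ramification over a prime divisor $B$.

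By the previous step and Lemma~\ref{lem:GM}, there is a component $M'$ of free maps of positive $B$-degree whose evaluation has geometrically irreducible generic fiber. Let
\[
I=(M\times\A^1)\times_\cX M'
\]
parametrize a handle in $M$ with a tooth in $M'$ attached by its point $0$. Then $I$ is irreducible, and $I\to M$ has geometrically irreducible generic fiber. These nodal curves are unobstructed with $\infty\mapsto x$ fixed, and they smooth to a single component $M''$ of very free maps through $x$. The universal curve of these deformations is normal, so it lifts to $\cX_{M''}$. Restriction to the handles embeds $\CC(\cX_{M''})$ in $\CC(I\times\PP^1)$, and hence in $\CC(\cX_M)$. By minimality the two fields agree.

Thus the lift of a handle to $\cX_M$ extends over its tooth. The space $I$ dominates $\cX_M\times_\cX M'$, which is irreducible. So a general $f'\in M'$ lifts through every point above $f'(0)$, and the cover has trivial monodromy along $f'$. But $f'$ meets $B$ transversely at a general point. Hence the cover is unramified over $B$.
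\end{proof}

\section{Attaching the components of a degenerate fiber}\label{sec:attach}
In this section we prove Proposition~\ref{prop:key}. Rational curves lift to finite \'etale covers, and so does a finite cover of $g$. We may therefore assume that the conclusion of Proposition~\ref{prop:jet} holds on $\cX$, and that $C$ has genus $\gamma\ge2$.

\subsection{The degeneration}
The following argument is taken from \cite{JLR1}. It does not use properness of $\cX$.

\begin{lemma}\label{lem:amplify}
If $g^*T_\cX$ is ample, a positive multiple of $[g]$ is the class of a map $g':C'\to\cX$ of the same genus with $H^1(g'^*T_\cX(-x-y))=0$ for all $x,y\in C'$.
\end{lemma}

\begin{proof}
Reduce modulo a large prime $p$, so that the bundle stays ample. For some $\epsilon>0$, each quotient line bundle of its $i$-th Frobenius pullback has degree at least $\epsilon p^i$. By Serre duality, the vanishing holds once $\epsilon p^i>2\gamma$. The pulled back map is then unobstructed and lifts to $\CC$, as in Lemma~\ref{lem:frob}.
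\end{proof}

The deformations of $g'$ dominate $\mathcal M_\gamma$ and have smooth universal evaluation. On a variety \'etale over their parameter space, choose a divisorial valuation centered at a point of $\overline{\mathcal M}_\gamma$ whose curve has only rational components. Apply semistable reduction to the coarse maps, after a finite extension, and spread out. We obtain a projective family of connected nodal curves $Y\to T$, with $Y$ and $T$ smooth, and a smooth divisor $T_0=\{t=0\}\subset T$, with the following properties.
\begin{itemize}
\item The divisor of $t$ on $Y$ is a reduced simple normal crossings divisor $E_1+\dots+E_b$ with $b\ge2$. Each $E_j$ is a $\PP^1$-bundle over $T_0$, with fiber $Z_j$.
\item There is a smooth morphism $\{t\ne0\}\to\cX$ whose coarse map extends to $Y\to X$.
\item The image $\beta\in N_1(X)$ of $\sum_j[Z_j]$ is a positive multiple of $[g]$.
\end{itemize}
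Let $\cY\to Y$ be the stack of $r$-th roots along each $E_j$. For sufficiently divisible $r\ge2$, Abhyankar's lemma, applied in the quotient charts of $\cX$, extends the morphism to
\[
F:\cY\longrightarrow\cX .
\]
Put
\begin{equation}\label{eq:balance}
d_j=-r\,E_j\cdot Z_j=r\sum_{i\ne j}E_j\cdot Z_i,\qquad d=\sum_jd_j .
\end{equation}
Both expressions for $d_j$ are $r$ times the number of nodes on $Z_j$.

\subsection{Anchors}
An ordinary point of an orbifold line $f$ is an \emph{anchor of type $j$} if the formal germ of $f$ there is $F\circ a$, where $a:\Spec\CC[[z]]\to\cY$ has contact order $d_j$ with $E_j$ and misses the other $E_i$.

The ideal of maximal minors of $dF$ contains a power $t^h$. Put $k=2h+2$. Suppose that a germ agrees with $F\circ a$ modulo $z^{kd_j}$, for $a$ as above. By Hensel's lemma it equals $F\circ a'$ for some $a'\equiv a$ modulo $z^{2d_j}$. So being an anchor of type $j$ depends only on the jet of length $kd_j$.

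\begin{lemma}\label{lem:attach}
There is an integer $c\ge kd$ with the following property. Suppose that $f:\PP^1\to\cX$ has $w$ anchors of each type, all distinct, and that $e(f)\ge cw$. Then there is an orbifold line $f':\cP\to\cX$ with
\[
[f']=[f]+rw\beta,\qquad e(f')\ge kdw,
\]
which has $dw$ roots, all of order $r$. They are divided into groups of sizes $d_jw$. At a root in the $j$-th group, the jet of length $k$ of $f'$ lifts through $F$ to a jet whose image in $Y$ is transverse to $E_j$ and misses the other $E_i$.
\end{lemma}

\begin{proof}
\emph{Smoothing near one anchor.} Let $a$ be the arc at an anchor of type $j$. Let $\Sigma$ be the blowup of $\Spec\CC[[z,s]]$ at the closed point. Write $\Lambda$ for the exceptional line and $H$ for the strict transform of $\{s=0\}$. Map $H$ to $Y$ by $a$. Map $\Lambda$ onto the fiber $Z_j$ through $a(0)$ with degree $r$, \'etale over the nodes, so that the two maps agree at $H\cap\Lambda$.

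By \eqref{eq:balance}, $\OO(E_j)$ and $\OO(d_j\Lambda)$ have the same degree on $\Lambda$. They cut out the same divisor on $H$. So on $H\cup\Lambda$ our map is a lift of the map $\Sigma\to[\A^1/\Gm]$ defined by $d_j\Lambda$, along the smooth map $Y\to[\A^1/\Gm]$ defined by $E_j$. The obstructions to extending it modulo the powers of $s$ lie in
\[
H^1\bigl(H\cup\Lambda,T_Y(-\log E_j)\bigr).
\]
This group vanishes, since $H$ is affine and the bundle on $\Lambda$ is an extension of the globally generated bundle $T_{E_j}|_\Lambda$ by $\OO$. By Grothendieck's existence theorem we get
\[
G:\Sigma\to Y,\qquad G^*E_j=d_j\Lambda .
\]
For $i\ne j$, the divisor $G^*E_i$ consists of $r\,E_i\cdot Z_j$ sections over $\CC[[s]]$. These sections are pairwise disjoint and miss $H$. After taking $r$-th roots along them, $G$ lifts to $\cY$, and $F\circ G$ agrees with $f$ on $H$.

\smallskip\noindent\emph{Extending over the handle.} Blow up $\PP^1\times\Spec\CC[[s]]$ at the $bw$ anchors in the closed fiber. Now let $H$ be the strict transform of that fiber, $\Lambda$ the sum of the exceptional lines, and $\sigma$ the sum of all the sections just found. By \eqref{eq:balance}, exactly $d_jw$ of the sections come from $E_j$. Let $\mathcal S$ be the stack of $r$-th roots along $\sigma$, with closed fiber $\mathcal S_0=H+\Lambda$. We keep the same letters for the pulled back divisors. For $\ell\ge1$, the map $f$ and the maps $F\circ G$ glue to a map $\psi$ from the divisor
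\[
\Theta=H+\ell\Lambda+k\sigma
\]
to $\cX$. The obstruction to extending from $\Theta+m\mathcal S_0$ to $\Theta+(m+1)\mathcal S_0$ lies in
\begin{equation}\label{eq:obstruction}
H^1\bigl(\mathcal S_0,\psi^*T_\cX(-\Theta)\bigr).
\end{equation}

The divisor $-\Theta$ has degree $\ell-1-kd_j$ on an exceptional line of type $j$, and degree $-(\ell-1)bw$ on $H$. The maps from the exceptional lines have bounded degree and a bounded number of roots of order $r$, so they lie in a bounded family. We can thus fix $\ell$, independently of $f$ and $w$, such that $\varpi_*\psi^*T_\cX(-\Theta)$ is globally generated on each of them. Put $c=\max(\ell b,kd)$. Then \eqref{eq:obstruction} vanishes, even after a further twist down by one general point of $H$.

So $\psi$ extends formally, and algebraizes to a map $\mathcal S\to\cX$ which agrees with the maps $F\circ G$ on $k\sigma$. Let $f'$ be its generic fiber. It has the stated class and jets. By semicontinuity, $f'^*T_\cX$ has no $H^1$ after twisting down by $k\sigma$ and one more point, so $e(f')\ge kdw$. These are conditions of finite type, and we specialize from $\CC((s))$ to $\CC$.
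\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Call $(f,w)$ \emph{admissible} if $w\ge1$, the map $f:\PP^1\to\cX$ has $w$ anchors of each type, all distinct, and $e(f)\ge kdw$. By Lemma~\ref{lem:glue} we can glue two admissible curves, or an admissible curve and a free curve, and keep all the anchors.

Proposition~\ref{prop:jet} gives, for each $j$, a map from $\PP^1$ with an anchor of type $j$ and $e\ge kd_j$. Gluing these gives an admissible pair. Admissible curves are very free, so by \eqref{eq:cheap} the number
\[
\lambda=\inf\bigl\{N\cdot[f]/w\ :\ (f,w)\text{ is admissible}\bigr\}
\]
is finite and nonnegative.

Fix $\epsilon>0$. Choose an admissible $(f_0,w_0)$ with $N\cdot[f_0]\le(\lambda+\epsilon)w_0$, and a very free $u$ with $N\cdot[u]\le\epsilon\,e(u)$. Glue $e(u)$ copies of $f_0$ and $cw_0$ copies of $u$. We get an admissible pair $(f,w)$ with $w=e(u)w_0$ and
\[
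e(f)\ge cw,\qquad N\cdot[f]\le\bigl(\lambda+(c+1)\epsilon\bigr)w .
\]

Let $f'$ be given by Lemma~\ref{lem:attach}. Apply Lemma~\ref{lem:frob} to $f'$, using the integer $d_j$ at the roots of the $j$-th group. Each of these $d_jw$ roots yields $(p-1)/d_j$ anchors of type $j$. So we get an orbifold line $f''$ of class $p[f']$, with $(p-1)w$ anchors of each type, and with $e(f'')\ge pkdw$.

It remains to remove the $dw$ roots of $f''$. At each of them, compose the map $B\mu_r\to\cX$ with the inversion of $\mu_r$, and extend it to $\varpi^*(0)\subset\cP_r$ by the retraction onto $B\mu_r$. Proposition~\ref{prop:jet} extends this to a map $\cP_r\to\cX$ with $e\ge1$. By Lemma~\ref{lem:frob}(2), these maps can be chosen independently of $p$. Let $\eta$ be the sum of their classes. Attach them to $f''$ at balanced twisted nodes. On each attached line, the pullback of $T_\cX$ twisted down by the node has no $H^1$. Hence we can smooth the nodes, keeping the anchors and the bound on $e$. The result is an admissible pair, and it shows that
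\[
\lambda\le\frac{p\,N\cdot([f]+rw\beta)+N\cdot\eta}{(p-1)w}.
\]
Let $p\to\infty$ and then $\epsilon\to0$. We get $\lambda\le\lambda+r\,N\cdot\beta$. So $N\cdot\beta\ge0$, and hence $N\cdot[g]\ge0$. \qed

\section{The cone of very free rational curves}
Here $\cX$ is again the root stack of the log smooth pair.

\subsection{Conclusion of the proof of Theorem~\ref{thm:class}}
Let $\mathsf P$ be the set of classes of positive minimal slope in the interior of $\Nef_1(X)$. It is an open convex cone containing $\alpha$. Let $\mathsf C$ be the set of positive linear combinations of classes of very free maps $\PP^1\to\cX$. It is nonempty by Theorem~\ref{thm:exist}. By Lemma~\ref{lem:glue}, each rational point of $\mathsf C$ has a multiple which is the class of a very free map. By Lemma~\ref{lem:converse}, the interior of $\mathsf C$ lies in $\mathsf P$. We show that it equals $\mathsf P$.

Lemma~\ref{lem:curves} and Proposition~\ref{prop:key} give the following.
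\begin{equation}\label{eq:dual}
\text{If $N$ satisfies \eqref{eq:cheap}, then $N\ge0$ on $\mathsf P$.}
\end{equation}
If $N$ vanishes on $\mathsf C$, this applies to $N$ and $-N$, so $N=0$. Thus $\mathsf C$ has nonempty interior.

Suppose that this interior is not all of $\mathsf P$. Since $\mathsf P$ is connected, it contains a boundary point $\gamma$ of $\mathsf C$. Choose $N\ne0$ with $N\ge0$ on $\mathsf C$ and $N\cdot\gamma=0$. Take rational points $\gamma_i\in\mathsf C$ converging to $\gamma$. By Lemma~\ref{lem:GM}, there are free maps $f_i$ of class $k_i\gamma_i$, with $k_i\to\infty$ and $e(f_i)\ge k_i\mu_{\gamma_i}-n$. Since $\mu_{\gamma_i}\to\mu_\gamma>0$, these maps are eventually very free, and
\[
0\le\frac{N\cdot[f_i]}{e(f_i)}\le\frac{N\cdot\gamma_i}{\mu_{\gamma_i}-n/k_i}\longrightarrow0 .
\]
By \eqref{eq:dual}, $N\ge0$ on the open set $\mathsf P$. But $N$ is nonzero and vanishes at $\gamma\in\mathsf P$. This is a contradiction. \qed

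\subsection{Surface examples}\label{sec:examples}
\subsubsection{A pair that is not of Fano type}
Let $X=\PP^1\times\PP^1$, let $D\in|\OO(a,3)|$ be any smooth curve with $a\ge5$, and take $\Delta=\frac12D$. Then $-(K_X+\Delta)$ is not pseudoeffective. For $x,y>0$, let $\alpha$ be the class with $\OO(u,v)\cdot\alpha=ux+vy$. We claim that
\[
\mu_\alpha>0\quad\Longleftrightarrow\quad y>(a-4)x .
\]
The right side says that $c_1(\cT)\cdot\alpha>0$. Assuming it, we must show that every invertible subsheaf of $\Omega_\cX$ has negative degree. Such a subsheaf is $\pi^*L$ with $L\subset\Omega_X$, or $\pi^*L(-\cD)$ with $L\subset\Omega_X(\log D)$, where $\cD$ is the root divisor. The degree is negative if $L\subset\Omega_X$. Otherwise $L=\OO(u,v)$ has nonzero residue, so $L\cdot D=3u+av\le0$. Wedging with the two summands of $\Omega_X$ gives $v\le1$ and $u\le a-2$. The degree is $(u-a/2)x+(v-3/2)y$. If $v\ge0$, then $u\le0$ and the degree is negative. If $v\le-1$, it is at most $\frac12((a-4)x-5y)<0$.

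So, for rational $x,y$, very free curves everywhere tangent to $D$ exist with bidegree proportional to $(x,y)$ exactly when $y>(a-4)x$.

\subsubsection{A fractional multiplicity}
Let $D\subset\PP^2$ be a smooth curve of degree $7$, and take $\Delta=\frac25D$, that is, $m=5/3$. Then $-(K_{\PP^2}+\Delta)$ is ample. Consider a general member of a covering family of rational curves of degree $q$, with $k$ contact points. Its logarithmic normal sheaf has degree $k-2-4q\ge0$. So at least $2k-7q\ge q+4\ge5$ of the contacts are transverse. To make the map an orbifold morphism in the sense of \cite{Cam}, each transverse contact needs coefficient at least $2/5$ on the source. The source then has nonnegative canonical degree. Thus Theorem~\ref{thm:campana} fails for fractional multiplicities, even if orbifold sources are allowed.

\part{Klt case}\label{part:klt}

\section{Descending a very free curve of a given class}
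We apply Theorem~\ref{thm:class} on a log resolution and descend along a relative minimal model program. This method is due to Chen and Tseng \cite[\S\S8--9]{CT2} and, independently, to Z.~Xu \cite{Xu}. We need the following result.

\begin{externaltheorem}[Chen--Tseng, {\cite[\S8 and the divisorial step of \S9]{CT2}}]
Let $\phi:Y\to Y_1$ be an extremal divisorial contraction of a projective $\QQ$-factorial variety, with exceptional divisor $E$. Suppose that $(Y,E+B)$ is plt, that $B$ has standard coefficients less than $1$, and that $-(K_Y+E+B)$ and $-E$ are $\phi$-ample. Then there is an integer $d\ge1$ with the following property. If $d\mid r$ and the root stack of $(Y,B+(1-1/r)E)$ has a very free rational curve $h$, then the root stack of $(Y_1,\phi_*B)$ has a very free rational curve of class $\phi_*[h]$.
\end{externaltheorem}

Here is the source of each assertion. By \cite[Lemma~8.2 and \S8.3]{CT2}, an orbifold model of $E$ is covered by free rational curves of normal degree $-d$ which are contracted by $\phi$. By \cite[Proposition~8.1]{CT2}, one can attach covers of these to $h$ and smooth the comb to a very free curve missing $E$. The teeth are contracted by $\phi$, so the class on $Y_1$ is unchanged.

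\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity of $\mu_\alpha>0$ is Lemma~\ref{lem:converse}(2). Assume that $\mu_\alpha>0$.

\smallskip\noindent\emph{The class on a resolution.} Let $p:V\to X$ be a log resolution with exceptional primes $F_j$, and let $\Delta_V$ be the strict transform of $\Delta$. Give the $F_j$ arbitrary finite multiplicities $\ell_j\ge2$. For $\alpha'\in\Nef_1(X)$, define $p^*\alpha'\in\Nef_1(V)$ by $E\cdot p^*\alpha'=p_*E\cdot\alpha'$. This class has degree zero on the $F_j$, so its minimal slope on the root stack over $V$ is $\mu_{\alpha'}$. Fix a rational class $\omega$ in the interior of $\Nef_1(V)$. For small rational $\epsilon>0$, put
\[
\widetilde\alpha=p^*(\alpha-\epsilon\,p_*\omega)+\epsilon\,\omega .
\]
This class is interior to $\Nef_1(V)$ and pushes forward to $\alpha$. By concavity and continuity,
\[
\mu_{\widetilde\alpha}\ge\mu_{\alpha-\epsilon p_*\omega}+\epsilon\mu_\omega>0 .
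\]
Theorem~\ref{thm:class} gives a very free rational curve over $V$ whose class pushes forward to a positive multiple of $\alpha$.

\smallskip\noindent\emph{Descent.} Since $(X,\Delta)$ is klt and $\QQ$-factorial, a $(K_V+\Delta_V+\sum F_j)$-MMP over $X$ with scaling contracts every $F_j$ and ends with $X$, see \cite[Theorem~3.5]{Bir}. Fix such an MMP. Choose $R\ge2$ such that its divisorial rays stay negative when the coefficients of the $F_j$ are moved within $[1-1/R,1]$.

We claim the following for each model in the sequence, and for all multiplicities $\ell_j\ge R$ on the surviving $F_j$. The root stack has a very free rational curve whose class pushes forward to a positive multiple of $\alpha$. We have proved this on $V$. It persists under a flip, since a general very free curve misses any given locus of codimension two. Suppose that a step contracts $E$. Fix the multiplicities on the other surviving divisors, and let $B$ be the resulting boundary without $E$. The hypotheses of divisorial descent hold by the choice of $R$ and the negativity lemma. Apply the claim before this step, with a multiplicity $r\ge R$ on $E$ which is divisible by $d$. Divisorial descent then gives the claim after the step.

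At the end we have a very free map $g:\PP^1\to\cX$ of the required class. The universal evaluation of its deformations is smooth. So a general deformation misses the intersections $D_i\cap D_j$ and is transverse to the root divisors, as in \cite[Lemma~5.2]{CT2}. Its contacts with $D_i$ then have order $m_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $X'\to X$ be a small $\QQ$-factorialization \cite[Corollary~1.4.3]{BCHM}. It is an isomorphism over $X^\circ$. Lemma~\ref{lem:converse}(1) gives (1)$\Rightarrow$(2). Given (2), Lemma~\ref{lem:amplify} gives a covering family of curves on which $\cT$ is ample, and Lemma~\ref{lem:converse}(2) gives (3).

Given (3), concavity and continuity provide a rational class of positive minimal slope in the interior of $\Nef_1(X')$. Apply Theorem~\ref{thm:main} to it. A general curve so obtained misses the preimage of $X\setminus X^\circ$, which has codimension at least two. Its class on $X$ is interior, because a nonzero pseudoeffective class pulls back to a nonzero pseudoeffective class. This proves (4). Finally, (4) implies (1), since the deformations of a very free curve have smooth two-point evaluation.
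\end{proof}

\end{document}
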